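\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathbb H}
\newcommand{\II}{\mathbb I}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\tO}{\widetilde O}
\newcommand{\PFR}{\textsf{PFR}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Algorithmic PFR and the nearest subspace]{An algorithmic Polynomial Freiman--Ruzsa theorem that finds the nearest subspace}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
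Let $A\subseteq\F_2^n$ be a set with doubling constant $K$, accessed through random samples and membership queries. We find the subspace nearest to $A$ in entropic Ruzsa distance, up to any additive error $\eta$, in time $(K/\eta)^{O(1)}\,\tO(n\log|A|)$. We also find a subspace of size at most $|A|$ of which $O(K^9)$ translates cover $A$, matching the best published existential exponent. This takes $\log|A|+K^{O(1)}$ samples and time $K^{O(1)}\,\tO(n\log|A|)$. If a membership test is accepted in place of generators, the numbers of samples and queries depend on neither $n$ nor $|A|$.

The method minimizes a submodular function on the lattice of subspaces by a stochastic subgradient process, whose steps are supplied by Ar\i kan's polar transform.
\end{abstract}

\maketitle

\section{Introduction}

A set $A\subseteq\F_2^n$ has \emph{doubling constant} at most $K$ if $|A+A|\le K|A|$. The basic examples are dense subsets of a union of few cosets of a subspace. Ruzsa~\cite{Ruz} showed that there are no others, with a loss exponential in a power of $K$, and recorded Marton's conjecture that the loss is polynomial. This is now the \emph{Polynomial Freiman--Ruzsa} ($\PFR$) theorem of Gowers, Green, Manners and Tao~\cite{GGMT}.

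Their proof uses entropy. For random variables $Y,Y'$ in $\F_2^n$, taken to be independent, put
\[
d[Y;Y']=\HH(Y+Y')-\tfrac12\HH(Y)-\tfrac12\HH(Y'),\qquad \Delta(Y)=\min_{Z\le\F_2^n}d[Y;U_Z],
\]
where $U_S$ is uniform on $S$ and logarithms are in base two. The first quantity is the \emph{entropic Ruzsa distance}. The second is the distance from $Y$ to the nearest subspace. The constants in the following statement are due to Liao~\cite{Liao}.

\begin{theorem}[$\PFR$ \cite{GGMT,Liao}]\label{thm:pfr}
Every random variable $Y$ in $\F_2^n$ satisfies $\Delta(Y)\le5\,d[Y;Y]$. Every set $A$ with $|A+A|\le K|A|$ is covered by $2K^9$ translates of a subspace of size at most $|A|$.
\end{theorem}

\subsection{Algorithmic PFR}
We consider algorithms that may draw uniform \emph{samples} from $A$ and make \emph{queries} to $\one_A$. Castro-Silva, Bri\"et, Arunachalam, Dutt and Gur~\cite{CBADG} found a covering subspace with $O(\log|A|+K)$ samples, $2^{O(K)}\tO(\log^2|A|)$ queries and time $K^{O(\log K)}\tO(n^4)+2^{O(K)}\tO(n^3)$. Arunachalam, Dutt, Grewal and Gupte~\cite{ADGG} then reduced all three resources to a polynomial in $n$ and $K$. Both theorems give $K^{O(1)}$ translates, with an unspecified exponent.

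Our first result has near-optimal dependence on the dimension and the exponent of Theorem~\ref{thm:pfr}. Throughout, $K\ge2$, and $\tO$ hides logarithmic factors. As in~\cite{CBADG}, the algorithm is given $n$, $K$ and $|A|$.

\begin{theorem}[Algorithmic $\PFR$]\label{thm:cover}
Let $A\subseteq\F_2^n$ satisfy $|A+A|\le K|A|$. There is a randomized algorithm that, with probability at least $2/3$, outputs a basis of a subspace $V$ with $|V|\le|A|$ such that $A$ is covered by
\[
O\big(\min\{K^9,\ K\cdot4^{\Delta(U_A)}\}\big)
\]
translates of $V$. It takes $\log|A|+K^{O(1)}$ samples, makes $K^{O(1)}\tO(\log|A|)$ queries and runs in time $K^{O(1)}\,n\cdot\tO(\log|A|)$.
\end{theorem}

The output has at least $\log|A|-O(\log K)$ vectors of $n$ bits, so for fixed $K$ the running time is near-linear in the size of the output. We also show that $\log|A|+K/5$ samples do not suffice (Proposition~\ref{prop:lower}).

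\subsection{The nearest subspace}
A worst-case exponent does not say whether a much better subspace exists for the set at hand. One would like to find the \emph{best} subspace. For the covering number this is impossible, because the best subspace may depend on a few points that the algorithm never sees (Proposition~\ref{prop:lower}). Our main result is that it is possible for the Ruzsa distance.

\begin{theorem}[Nearest subspace]\label{thm:nearest}
Let $A\subseteq\F_2^n$ satisfy $|A+A|\le K|A|$, and let $0<\eta<1$. There is a randomized algorithm that, with probability at least $2/3$, outputs a spanning set of a subspace $V$ with
\begin{equation}\label{eq:nearest}
d[U_A;U_V]\le\min_{Z\le\F_2^n}d[U_A;U_Z]+\eta.
\end{equation}
It takes $\log|A|+(K/\eta)^{O(1)}$ samples, makes $(K/\eta)^{O(1)}\tO(\log|A|)$ queries and runs in time $(K/\eta)^{O(1)}\,n\cdot\tO(\log|A|)$.
\end{theorem}

Thus any improvement of the constant $5$ in Theorem~\ref{thm:pfr} is attained by this same algorithm. If $5$ can be replaced by $c$, then Theorem~\ref{thm:cover} gives $O(K^{2c+1})$ translates.

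The terms involving $\log|A|$ arise only from writing down generators. An \emph{oracle} for a subspace $V$ is a pair of randomized procedures with access to $A$. The first decides whether any given $x$ lies in $V$, with error probability at most $1/10$. The second samples from a law within total variation distance $1/10$ of $U_V$.

\begin{theorem}[Local algorithm]\label{thm:local}
Under the hypotheses of Theorem~\ref{thm:nearest}, there is a randomized algorithm that, with probability at least $0.9$, outputs an oracle for a subspace $V$ satisfying~\eqref{eq:nearest} and an estimate of $\Delta(U_A)$ with error at most $\eta$. The algorithm, and each call to the oracle, use $(K/\eta)^{O(1)}$ samples and queries and time $(K/\eta)^{O(1)}n$. The value of $|A|$ is not needed.
\end{theorem}

The exponents in $K^{O(1)}$ are absolute but very large. We do not determine the optimal covering exponent.

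\subsection{Polarization and submodular minimization}
The function $W\mapsto d[U_A;U_W]$ is submodular on the lattice of subspaces. To minimize it we use a rounding procedure that turns a distribution $Y$ into a random subspace $R$. In expectation, $R$ is about as close as $Y$ is to every fixed subspace, simultaneously. The procedure repeatedly replaces $Y$ by $Y_1+Y_2$ or by $(Y_1\mid Y_1+Y_2=z)$, each with probability $1/2$, where $Y_1,Y_2$ are independent copies of $Y$.

This is Ar\i kan's polar transform~\cite{Ari}, whose limits over $\F_2^n$ were studied by Abbe and Telatar~\cite{AT}. Our square-root potential is modelled on the one used by Guruswami and Xia~\cite{GX}. Abbe, Sandon, Shashkov and Viazovska~\cite{ASSV} earlier used $\PFR$ to force an entropy gain of this kind. We represent a distribution by a sampler and a coin. That representation, its \emph{slack}, and the implementation of sums and fibres are from~\cite{ADGG}. We replace their bucketing step by a saturation step that causes only multiplicative errors.

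Rounding once only approximates the nearest subspace within a constant factor in the distance. To reach the optimum, we maintain a chain of subspaces and round inside each of its layers. Chains were used by Hamada and Hirai~\cite{HH} for submodular minimization over subspaces, and our process is a discrete stochastic counterpart of their convex relaxation. It runs in time exponential in the dimension. We therefore first trap the optimum between two subspaces whose dimensions differ by $O(\log K)$.

\subsection{Structure of the paper}
Section~\ref{sec:polar} treats explicitly given distributions. Section~\ref{sec:round} implements rounding with samples and queries. Section~\ref{sec:nearest} proves Theorem~\ref{thm:local}, and Section~\ref{sec:proofs} proves Theorems~\ref{thm:cover} and~\ref{thm:nearest}. Lower bounds are in Section~\ref{sec:lower}.

\subsection{Notation}
We write $k=\log K$ and $X=U_A$, so $d[X;X]\le k$. The quotient map by a subspace $Z$ is $\pi_Z$. Summands are independent unless stated otherwise. Put
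\[
a_Z(Y)=\HH(\pi_ZY)=\HH(Y+U_Z)-\dim Z,\qquad
b_Z(Y)=\HH(Y+U_Z)-\HH(Y)=\dim Z-\HH(Y\mid\pi_ZY).
\]
These quantities are nonnegative and satisfy
\begin{equation}\label{eq:ab}
a_Z(Y)+b_Z(Y)=2\,d[Y;U_Z],\qquad a_Z(Y)-b_Z(Y)=\HH(Y)-\dim Z.
\end{equation}
For a subspace $R$ we write $a_Z(R)=a_Z(U_R)=\dim R/(R\cap Z)$ and $b_Z(R)=b_Z(U_R)=\dim Z/(R\cap Z)$.

We use the following standard facts; see~\cite{GGMT}. The distance $d$ obeys the triangle inequality, $\HH(Y+Y')-\HH(Y)\le2d[Y;Y']$, and
\begin{equation}\label{eq:KV}
\HH(Y+Y'+Y'')\le\HH(Y+Y')+\HH(Y+Y'')-\HH(Y).
\end{equation}
For any pair $(Y,S)$, the function $\psi(W)=\HH(\pi_WY\mid S)$ is decreasing and $\psi(W)+\dim W$ is increasing. Submodularity of entropy gives
\begin{equation}\label{eq:submod}
\psi(W\cap W')+\psi(W+W')\le\psi(W)+\psi(W').
\end{equation}
Two laws on $L$ points at total variation distance $\eps$ have entropies differing by $O(\eps\log(2L/\eps))$.

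An \emph{operation} is a sample, a query, a vector addition or a bit operation, and takes time $O(n)$. Choices with rational probabilities are made exactly. Bounds on expected cost are turned into worst-case bounds by aborting long runs.

\section{Polarization and subspaces}\label{sec:polar}

In this section we show that the polar transform converges quickly to a subspace. We then use it to minimize entropy over all subspaces of an explicitly given space.

\subsection{The polar step}
A \emph{polar step} replaces the law of $Y$ by a random law $Y^*$. With probability $1/2$ this is the law of $Y_1+Y_2$. Otherwise it is the law of $(Y_1\mid Y_1+Y_2=z)$, with $z$ drawn from $Y_1+Y_2$. Define
\[
\Phi(Y)=\min_Z\Big(\sqrt{a_Z(Y)}+\sqrt{b_Z(Y)}\Big),\qquad \rho=1-2^{-14}.
\]
By~\eqref{eq:ab} and the triangle inequality, $d[Y;Y]\le2\Delta(Y)\le\Phi(Y)^2\le4\Delta(Y)$.

\begin{lemma}[Contraction]\label{lem:contract}
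For every subspace $Z$ we have $\E\,a_Z(Y^*)\le a_Z(Y)$ and $\E\,b_Z(Y^*)\le b_Z(Y)$. Moreover, $\E\,\Phi(Y^*)\le\rho\,\Phi(Y)$.
\end{lemma}

\begin{proof}
Let $a,b$ be the values of $a_Z,b_Z$ at $Y$. Let $a^+,b^+$ be their values at the sum, and $a^-,b^-$ their averages over the fibres. Then
\[
a^++a^-\le\HH(\pi_Z(Y_1+Y_2))+\HH(\pi_ZY_1\mid\pi_Z(Y_1+Y_2))=2a.
\]
With $\delta=d[Y;Y]$, the sum has entropy $\HH(Y)+\delta$ and the fibres have average entropy $\HH(Y)-\delta$. So~\eqref{eq:ab} gives $b^++b^-\le2b$ and $(a^+-a)+(b-b^+)=\delta$.

Now let $Z$ attain $\Phi=\Phi(Y)$, which we may assume is positive. Theorem~\ref{thm:pfr} gives $\delta\ge\Phi^2/20$, so one of $a^+-a$ and $b-b^+$ equals some $u\ge\Phi^2/40$. In the first case $u\le a\le\Phi^2$, and Jensen's inequality gives
\[
\E\sqrt{a_Z(Y^*)}\le\frac{\sqrt{a+u}+\sqrt{a-u}}2\le\sqrt a-\frac{u^2}{8a^{3/2}}\le\sqrt a-\frac{\Phi}{12800},
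\qquad \E\sqrt{b_Z(Y^*)}\le\sqrt b.
\]
The second case is the same with $a$ and $b$ exchanged.
\end{proof}

If $Y$ has law $\mu$, define its \emph{overlap} by $o(x)=\sum_y\min\{\mu(y),\mu(y+x)\}$.

\begin{lemma}[The limiting subspace]\label{lem:end}
Suppose that $\Phi=\Phi(Y)\le1/100$, and let $R$ attain $\Phi$. Then $Y$ is within total variation distance $\Phi$ of the uniform law on a coset of $R$. Hence $o(x)\ge0.98$ for $x\in R$ and $o(x)\le0.02$ for $x\notin R$. For every subspace $Z$,
\[
a_Z(R)\le a_Z(Y)+\Phi^2,\qquad b_Z(R)\le b_Z(Y)+\Phi^2.
\]
\end{lemma}

\begin{proof}
The relative entropy of $Y$ with respect to $Y+U_R$ is $b_R(Y)$. By Pinsker's inequality these laws are within distance $\sqrt{b_R(Y)}$. Some coset of $R$ has probability at least $2^{-a_R(Y)}\ge1-\sqrt{a_R(Y)}$, which proves the first claim. The overlap is one minus the distance between $Y$ and $Y+x$, which gives the second. Finally, \eqref{eq:KV} gives $\dim(R+Z)\le\HH(Y+U_R)+\HH(Y+U_Z)-\HH(Y)$. Subtract $\dim Z$ or $\dim R$.
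\end{proof}

A \emph{table} for a distribution lists an integer weight for every point of the underlying space.

\begin{corollary}[Rounding a table]\label{cor:table}
Given a table for $Y$ on $\F_2^D$ and $0<\eps<1$, one can produce a random subspace $R$, in time polynomial in the length of the table and $1/\eps$, such that for every $Z$,
\[
\E\dim R\le\HH(Y)+\eps,\qquad \E\dim(R\cap Z)\ge\HH(Y\mid\pi_ZY)-\eps.
\]
\end{corollary}

\begin{proof}
Perform $\ell=O(\log(2D/\eps))$ polar steps to obtain $Y_\ell$. Each step doubles the bit length of the weights and adds at most $D$, so this takes polynomial time. Output $R=\{x:o(x)>1/2\}$ if this is a subspace, and $R=\{0\}$ otherwise. Then $a_Z(R)\le a_Z(Y_\ell)+100D\,\Phi(Y_\ell)$, and likewise for $b_Z$. Indeed, this follows from Lemma~\ref{lem:end} if $\Phi(Y_\ell)\le1/100$, and is trivial otherwise. Take expectations and use Lemma~\ref{lem:contract} and $\Phi(Y)\le\sqrt D$. The two claims are the resulting bounds for $a_{\{0\}}$ and $b_Z$.
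\end{proof}

\subsection{Minimizing over all subspaces}
The space $\F_2^D$ has $2^{\Theta(D^2)}$ subspaces. The next result optimizes over them in time $2^{O(D)}$.

\begin{theorem}[Entropy minimization]\label{thm:table}
Let $(Y,S)$ be given by a table, with $Y\in\F_2^D$, and fix a rational $\lambda\in[0,1]$. With probability $1-\zeta$, one can find a subspace minimizing
\[
\varphi(W)=\HH(\pi_WY\mid S)+\lambda\dim W
\]
up to an additive error $\eta$, in time polynomial in the length of the table, $1/\eta$ and $\log(1/\zeta)$.
\end{theorem}

\begin{proof}
Put $\psi(W)=\HH(\pi_WY\mid S)$ and $\bar\psi(W)=\psi(W)+\dim W$, so that $\varphi=(1-\lambda)\psi+\lambda\bar\psi$. Fix a minimizer $Z$. Let $M=\lceil6D/\eta\rceil$ and $\eps=1/(3M^2)$.

\emph{Rounding in a layer.} Given $P\le Q$, draw a value of $(S,\pi_QY)$. Translate the conditional law of $\pi_PY$ to $Q/P$ and apply Corollary~\ref{cor:table}. This gives a subspace $R$ with $P\le R\le Q$ and
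\begin{align}
\E\dim R-\dim P&\le\psi(P)-\psi(Q)+\eps,\label{eq:layer1}\\
\E\dim(R\cap Z)-\dim(P\cap Z)&\ge\psi(P\cap Z)-\psi(Q\cap Z)-\eps.\label{eq:layer2}
\end{align}
To see~\eqref{eq:layer2}, put $Z'=P+(Q\cap Z)$. Then $R\cap Z'=P+(R\cap Z)$, so the left side equals $\E\dim(R\cap Z')/P$. By the corollary this is at least $\psi(P)-\psi(Z')-\eps$. Now apply~\eqref{eq:submod} to $P$ and $Q\cap Z$.

\emph{The process.} We maintain a chain
\[
\F_2^D=W_0\ge W_1\ge\dots\ge W_M\ge W_{M+1}=\{0\},
\]
starting with $W_1=\dots=W_M=\{0\}$. In each step, round in every layer to obtain $W_{j+1}\le R_j\le W_j$ for $0\le j\le M$. With probability $1-\lambda$ \emph{move up}, replacing $W_j$ by $R_{j-1}$ for all $1\le j\le M$. Otherwise \emph{move down}, replacing $W_j$ by $R_j$. Either move produces a chain. Consider the potential
\begin{align*}
\Pi&=\sum_{j=1}^M\big((2j-1)\,a_Z(W_j)+(2M-2j+1)\,b_Z(W_j)\big)\\
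&=M^2\dim Z+\sum_{j=1}^M\big((2j-1)\dim W_j-2M\dim(W_j\cap Z)\big).
\end{align*}
It is nonnegative, and initially at most $M^2D$.

\emph{Moving up.} Write $p_j=\psi(W_j)$ and $v_j=\psi(W_j\cap Z)$. The terms $\eps$ in~\eqref{eq:layer1} and~\eqref{eq:layer2} contribute $3M^2\eps=1$ in total. So the expected change in $\Pi$ is at most
\[
1+\sum_{j=1}^M(2j-1)(p_j-p_{j-1})-2M(v_M-v_0)
=1+(p_M-p_0)+2M(p_M-v_M+v_0)-2\sum_{j=1}^Mp_j.
\]
Since $p_M-p_0\le D$, $p_M\le v_M$ and $v_0=\psi(Z)$, this is at most $1+D-2\sum_j(\psi(W_j)-\psi(Z))$.

\emph{Moving down.} Write $q_j=\bar\psi(W_j)$ and $r_j=\bar\psi(W_j\cap Z)$, so that $r_{M+1}=q_{M+1}$. The expected change is at most
\[
1+\sum_{j=1}^M(2j-1)(q_{j+1}-q_j)-2M(r_{M+1}-r_1)
=1+(q_1-q_{M+1})+2Mr_1-2\sum_{j=1}^Mq_j.
\]
Since $q_1-q_{M+1}\le D$ and $r_1\le\bar\psi(Z)$, this is at most $1+D-2\sum_j(\bar\psi(W_j)-\bar\psi(Z))$.

Averaging the two moves, the expected change is at most $2D-2\sum_j(\varphi(W_j)-\varphi(Z))$. Run $M^2$ steps. As $\Pi\ge0$, the average of $\E[\varphi(W_j)-\varphi(Z)]$ over all steps and all $j$ is at most $3D/(2M)\le\eta/4$. With probability at least $1/2$, some visited subspace is therefore within $\eta/2$ of the minimum. Repeat $O(\log(1/\zeta))$ times, evaluate $\varphi$ to within $\eta/4$ on all visited subspaces, and return the best.
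\end{proof}

\section{Rounding with samples and queries}\label{sec:round}

We now carry out polarization without tables. The difficulty is to keep the cost of sampling polynomial while preserving the inequalities of Lemma~\ref{lem:contract}.

\subsection{Sources}
The following definition and lemma are taken from~\cite{ADGG}, in different notation.

\begin{definition}[Source]
A \emph{source of cost $T$} is a nonzero function $f:\F_2^n\to[0,1]$ with two procedures. The \emph{coin}, given $x$, returns heads with probability $f(x)$. The \emph{sampler} returns $Y$ with law $f/\|f\|_1$, where $\|f\|_1=\sum_xf(x)$. Each uses at most $T$ operations in expectation, and different runs are independent. The \emph{slack} of $f$ is
\[
s(f)=\E\log(1/f(Y))=\HH(Y)-\log\|f\|_1\ge0.
\]
\end{definition}

For example, $\one_A$ is a source of cost $O(1)$ and slack $0$.

\begin{lemma}[Sums and fibres]\label{lem:ops}
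Let $f,g$ be sources of cost $T$ with laws $Y,Y'$.
\begin{enumerate}
\item The law $Y+Y'$ has a source of cost $O(T)$ and slack at most $s(f)+2d[Y;Y']$.
\item The law $(Y\mid Y+Y'=z)$ has a source $h_z$ of cost $O(T/p_z)$, where $0<p_z\le1$. For $z$ drawn from $Y+Y'$, we have $\E\,s(h_z)=s(f)+s(g)$ and $\E\log(1/p_z)\le s(g)+2d[Y;Y']$.
\end{enumerate}
\end{lemma}

\begin{proof}
For the sum, use $x\mapsto\E f(x+Y')$, which has the same total mass as $f$. For the fibre, use $h_z(x)=f(x)g(x+z)$. To sample from it, draw $Y$ and accept if the coin of $g$ at $Y+z$ shows heads. The acceptance probability is $p_z=\|g\|_1\Pr[Y+Y'=z]$, so $\E\log(1/p_z)=s(g)+\HH(Y+Y')-\HH(Y')$.
\end{proof}

Repeated fibres make the slack grow. We reduce it by boosting the coin.

\begin{lemma}[Saturation]\label{lem:sat}
Let $f$ be a source of cost $T$ with law $Y$. Suppose we are given $0<\beta\le1/10$ and $w\ge\Phi(Y)^2+4$, and put $\Lambda=\lceil w/\beta\rceil$. There is a randomized construction of a source with law $Y'$ such that, on an event of probability at least $1-\beta$:
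\begin{enumerate}
\item its slack is $O(\Lambda)$;
\item its cost, and the number of calls to $f$ made in constructing it, are at most $2^{s(f)+O(\Lambda)}T$;
\item $a_Z(Y')\le a_Z(Y)/(1-2\beta)$ and $b_Z(Y')\le b_Z(Y)/(1-2\beta)$ for every subspace $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Draw $Y$ and flip its coin until the first head. Let $F$ be the number of flips, and put
\[
N=\lceil2^{-3\Lambda}F\rceil,\qquad f_N=1-(1-f)^N.
\]
The coin for $f_N$ makes $N$ flips. The sampler draws a fresh $Y$, flips its coin $N-1$ times, and accepts with probability $1/(1+\text{number of heads})$. A point $y$ is accepted with probability $f_N(y)/(Nf(y))$, so the output has the correct law. Let $p$ be the overall acceptance probability. The cost is $O(NT/p)$.

Let $R$ attain $\Phi(Y)$, and put $m=\dim R-\log\|f\|_1$. If $\mu$ is the law of $Y$ and $C$ is the coset of $R$ containing $Y$, then
\[
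\log\frac1{f(Y)}-m=\log\frac1{\mu(C)}-\log\big(|R|\,\mu(Y\mid C)\big).
\]
The first term on the right is nonnegative with mean $a_R(Y)$. The second has mean $b_R(Y)$, and its negative part has mean at most $\max_{t>0}t\log(1/t)<1$. Hence
\[
\E\,|\log(1/f(Y))-m|\le w-2,\qquad\text{and so}\qquad m\le s(f)+w.
\]
The variable $\xi=Ff(Y)$ has mean $1$ and satisfies $\Pr[\xi\le t]\le t$, so $\E|\log\xi|\le2$. Therefore $|\log F-m|\le\Lambda$ with probability at least $1-\beta$. Fix such an $F$. Then $N-1\le2^{m-2\Lambda}$ and $N\ge2^{m-4\Lambda}$.

Since $1-f_N/(Nf)\le\min\{1,(N-1)f\}$, we have
\[
1-p\le\Pr[f(Y)>2^{\Lambda-m}]+2^{-\Lambda}\le2\beta.
\]
This gives (2). The new law $\mu'$ satisfies $\mu'\le\mu/p$, and $f_N\ge\frac12\min\{1,Nf\}$. It follows that $s(f_N)\le(1+w+4\Lambda)/p$, which is (1).

The inequality $\mu'\le\mu/p$ and concavity of entropy give $a_Z(Y')\le a_Z(Y)/p$. For $b_Z$, order the points of a coset $C$ of $Z$ by decreasing $f$. Along this order, on the support of $f$, the function $f_N$ decreases and $f_N/f$ increases. Thus $\mu(\cdot\mid C)$ majorizes $\mu'(\cdot\mid C)$, so $\HH(Y'\mid Y'\in C)\ge\HH(Y\mid Y\in C)$. Consequently
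\[
b_Z(Y')=\sum_C\mu'(C)\big(\dim Z-\HH(Y'\mid Y'\in C)\big)\le b_Z(Y)/p.\qedhere
\]
\end{proof}

\subsection{The rounding algorithm}
An oracle has \emph{cost $T$} if both of its procedures always use at most $T$ operations.

\begin{proposition}[Rounding a source]\label{prop:round}
Fix $0<\gamma\le1/100$. Let $f$ be a source of cost $T$ with law $Y$, and let $\kappa\ge\max\{1,s(f),\Delta(Y)\}$ be given. There is an algorithm using $2^{O_\gamma(\kappa)}T$ operations, and an event $\cG$ of probability at least $1-\gamma$, with the following properties. On $\cG$, the output is an oracle of cost $2^{O_\gamma(\kappa)}T$ for a subspace $R$. For every subspace $Z$,
\[
\E[a_Z(R)\one_\cG]\le1.01\,a_Z(Y),\qquad \E[b_Z(R)\one_\cG]\le1.01\,b_Z(Y).
\]
\end{proposition}

\begin{proof}
For $t\ge0$ set
\[
\beta_t=\frac{\gamma}{10(t+1)^2},\qquad u_t=\frac{3\sqrt\kappa\,\rho^t}{\beta_t},\qquad w_t=u_t^2+4,\qquad \Lambda_t=\lceil w_t/\beta_t\rceil.
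\]
Let $\ell=O_\gamma(\log2\kappa)$ be the first index with $u_\ell\le1/100$. Start with $Y_0=Y$. In round $t=0,\dots,\ell-1$, saturate with parameters $\beta_t,w_t$, and then perform a polar step using Lemma~\ref{lem:ops}. Call the resulting law $Y_{t+1}$.

Round $t$ is \emph{good} if the following three conditions hold:
\begin{itemize}
\item $\Phi(Y_t)\le u_t$;
\item the event of Lemma~\ref{lem:sat} occurs;
\item if a fibre is taken, then $s(h_z)+\log(1/p_z)$ is at most $1/\beta_t$ times its mean.
\end{itemize}
Let $\cG_t$ be the event that all rounds before $t$ are good. Since $\sum\beta_t\le\gamma/6$, we have $\prod(1-2\beta_t)^{-1}\le1.004$. Lemmas~\ref{lem:contract} and~\ref{lem:sat} give, by induction,
\begin{equation}\label{eq:super}
\E[a_Z(Y_t)\one_{\cG_t}]\le1.004\,a_Z(Y),\qquad
\E[b_Z(Y_t)\one_{\cG_t}]\le1.004\,b_Z(Y),\qquad
\E[\Phi(Y_t)\one_{\cG_t}]\le\beta_tu_t.
\end{equation}
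Each of the three conditions is thus the first to fail with probability at most $\beta_t$. So $\cG_\ell\cap\{\Phi(Y_\ell)\le1/100\}$ has probability at least $1-\gamma/2$.

In a good round, the saturated source has slack and self-distance $O(\Lambda_t)$. The round therefore ends with slack $O(\Lambda_t/\beta_t)$. It multiplies the cost by at most $2^{s+O(\Lambda_t/\beta_t)}$, where $s$ is the slack at its start. Now
\[
\sum_{t<\ell}\Lambda_t/\beta_t=O_\gamma\Big(\kappa\sum_t(t+1)^8\rho^{2t}+\ell^5\Big)=O_\gamma(\kappa).
\]
So the final source has slack $O_\gamma(\kappa)$ and cost $2^{O_\gamma(\kappa)}T$. The expected work done in good rounds obeys the same bound. Impose a budget of this form that is exceeded in good rounds with probability at most $\gamma/2$. Let $\cG$ be the event that $\cG_\ell$ holds, $\Phi(Y_\ell)\le1/100$, and the budget is respected.

On $\cG$, let $R$ be the subspace of Lemma~\ref{lem:end} for $Y_\ell$. As $a_Z(R)$ is an integer, that lemma gives $a_Z(R)\le a_Z(Y_\ell)/(1-10^{-4})$, and likewise for $b_Z$. The required expectations now follow from~\eqref{eq:super}.

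It remains to describe the oracle. The sum of two samples from $Y_\ell$ is within distance $0.02$ of $U_R$. To test a point $x$, draw $y$ from the law $\mu$ of $Y_\ell$. Repeatedly choose one of $y$ and $y+x$ at random and flip its coin. Accept if the first head comes from the second choice. This happens with probability
\[
\sum_y\frac{\mu(y)\mu(y+x)}{\mu(y)+\mu(y+x)}\in[o(x)/2,\ o(x)].
\]
If $s\ge1$ bounds the slack, stopping after $2^{100s+4}$ flips changes this probability by at most $0.02$, by Markov's inequality. Lemma~\ref{lem:end} then leaves a constant gap between $x\in R$ and $x\notin R$. Repeat the test a constant number of times, and truncate both procedures at a large multiple of their expected cost.
\end{proof}

Oracles can be amplified to error $\eps$ at a cost factor $O(\log^2(1/\eps))$. For the test, take a majority vote. For the sampler, discard samples that fail the amplified test and add $O(\log(1/\eps))$ of the rest. This works because adding independent laws at distances $t,t'$ from $U_R$ gives distance at most $2tt'$. Below, every procedure has a fixed budget of calls, and oracles are nested only to a bounded depth. Taking $\eps$ much smaller than the inverse of that budget, we may treat subspace oracles as exact.

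\section{Finding the nearest subspace}\label{sec:nearest}

In this section we prove Theorem~\ref{thm:local}. Put
\[
\psi(W)=\HH(\pi_WX),\qquad \varphi_\lambda(W)=\psi(W)+\lambda\dim W.
\]
Then $d[X;U_W]=\varphi_{1/2}(W)-\frac12\log|A|$. Fix a minimizer $H$ of $\varphi_{1/2}$. By~\eqref{eq:submod} and minimality, every subspace $W$ satisfies
\begin{align}
\psi(W)-\psi(W+H)&\ge\psi(W\cap H)-\psi(H)\ge\tfrac12b_H(W),\label{eq:up}\\
\psi(W\cap H)-\psi(W)&\le\psi(H)-\psi(W+H)\le\tfrac12a_H(W).\label{eq:down}
\end{align}

\subsection{Nearby subspaces}
Call $W$ \emph{nearby} if $d[X;U_W]=O(k)$. The implied constant is absolute and will be increased a bounded number of times. By Theorem~\ref{thm:pfr}, $H$ is nearby. Write $B(W)=\max_x|A\cap(x+W)|$.

\begin{lemma}[Covering and estimation]\label{lem:nearby}
The set $A$ meets at most $K|A|/B(W)$ cosets of $W$, and
\[
B(W)\ge2^{-a_W(X)}|A|=2^{-b_W(X)}|W|.
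\]
Suppose that $W$ is nearby and has an oracle of cost $K^{O(1)}$. Then $d[X;U_W]$, $\log(B(W)/|A|)$ and $\log(|W|/|A|)$ can be estimated to within $\eta$, with probability $1-\zeta$, in $(K/\eta\zeta)^{O(1)}$ operations.
\end{lemma}

\begin{proof}
Adding a largest piece $A\cap(x+W)$ to one representative of each coset meeting $A$ gives disjoint subsets of $A+A$. This proves the first claim. The second holds because the largest atom of $\pi_WX$ is at least $2^{-\HH(\pi_WX)}$.

If $W$ is nearby, then $\pi_WX$ takes $K^{O(1)}$ values. Sorting samples into cosets approximates its law, and hence $a_W(X)$ and $B(W)/|A|$. For an empirically heaviest coset $x+W$, both probabilities in
\[
|W|/|A|=\Pr[X\in x+W]\,/\,\Pr[x+U_W\in A]
\]
are at least $K^{-O(1)}$ and can be estimated. Now use~\eqref{eq:ab}.
\end{proof}

Apply Proposition~\ref{prop:round} to $\one_A$, and use Markov's inequality with $Z=H$. With probability $0.99$, we obtain an oracle of cost $K^{O(1)}$ for a nearby subspace $V_0$. We fix $V_0$ from now on. The next lemma gives coordinates on the part of $V_0$ that matters.

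\begin{lemma}[Labels]\label{lem:labels}
With probability $0.99$, in $K^{O(1)}$ operations one can construct a procedure of cost $K^{O(1)}$ that computes a linear map $\chi:V_0\to\F_2^m$ with $m=K^{O(1)}$ and $\ker\chi\le H$. Its error probability on each input is at most $1/10$.
\end{lemma}

\begin{proof}
Let $H_0=H\cap V_0$, which has codimension $O(k)$ in $V_0$. Let $\theta=K^{-C}$ with $C$ large. Let $\Gamma$ be the set of linear functionals $\xi$ on $V_0$ such that
\begin{equation}\label{eq:large}
\Big|\sum_{v\in V_0}\one_A(x+v)(-1)^{\xi(v)}\Big|\ge\theta|A|\quad\text{for some }x.
\end{equation}
Let $W\ge H_0$ be the common kernel in $V_0$ of those $\xi\in\Gamma$ that vanish on $H_0$. We claim that $W=H_0$.

Apply Fourier inversion on each coset of $V_0$. The difference between the laws of $\pi_{H_0}X$ and $\pi_{H_0}(X+U_W)$ involves only functionals that vanish on $H_0$ but not on $W$. None of these lies in $\Gamma$, so the laws differ by at most $\theta$ at each point. They are supported on $K^{O(1)}$ points, with an exponent independent of $C$. For large $C$ their entropies differ by less than $1/4$, so
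\[
\psi(H_0)>\psi(W)+\dim W/H_0-\tfrac14.
\]
But $W\cap H=H_0$, and~\eqref{eq:down} gives $\psi(H_0)\le\psi(W)+\frac12\dim W/H_0$. This proves the claim. It now suffices to compute $K^{O(1)}$ linear functionals that include all of $\Gamma$.

We use the local form of the Goldreich--Levin algorithm~\cite{GL}. Every coset occurring in~\eqref{eq:large} has $X$-probability at least $\theta$, so $K^{O(1)}$ samples $x$ meet all such cosets with high probability. Put $\theta'=\theta|A|/|V_0|\ge K^{-O(1)}$. Draw $u_1,\dots,u_r$ uniformly from $V_0$. For each sampled $x$ and each $\sigma\in\F_2^{r+1}$, define $g:V_0\to\F_2$ by letting $(-1)^{g(v)}$ be the sign of
\[
\sum_{\emptyset\ne I\subseteq[r]}(-1)^{\sigma_0+\sum_{i\in I}\sigma_i}\,\one_A\Big(x+v+\sum_{i\in I}u_i\Big).
\]
Suppose $(x,\xi)$ satisfies~\eqref{eq:large}, $\sigma_i=\xi(u_i)$ for $i\ge1$, and $(-1)^{\sigma_0}$ is the sign of the sum in~\eqref{eq:large}. The query points are pairwise independent. By Chebyshev's inequality, $g(v)\ne\xi(v)$ with probability at most $\theta'^{-2}/(2^r-1)$. By Parseval's identity there are at most $\theta'^{-2}$ such $\xi$ for each $x$. So for a suitable $r=O(k)$, with high probability every $\xi\in\Gamma$ agrees with some $g$ on $99\%$ of $V_0$.

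The probability that $g(u)+g(v)\ne g(u+v)$ lies between the distance from $g$ to the linear functions and three times that distance~\cite{BLR}. Estimate this probability to within $0.01$, and keep $g$ if the estimate is at most $0.05$. The good functions are kept. Each survivor is within $0.06$ of a linear functional, whose value at $v$ is computed by a majority vote over $g(v+u)+g(u)$. These functionals are the coordinates of $\chi$.
\end{proof}

We amplify this procedure as we do oracles, and compute $\chi(V_0)$ as the span of the labels of $K^{O(1)}$ samples. Call a subspace \emph{listed} if it is given in the form
\[
\chi^{-1}(E)+\operatorname{Span}(v_1,\dots,v_r),
\]
where $r=O(k)$ and $E$ is an explicit subspace of codimension $O(k)$ in $\chi(V_0)$. A listed subspace is nearby and contains $\ker\chi$. It has an oracle of cost $K^{O(1)}$, obtained by enumerating the $2^r$ combinations of the $v_i$ and by rejection sampling from $V_0$. This oracle calls only $V_0$ and $\chi$, so costs do not accumulate as we pass from one listed subspace to another. We always write listed subspaces of $V_0$ with $r=0$, and those containing $V_0$ with $E=\chi(V_0)$ and $r$ minimal.

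\begin{lemma}[Minimizing in an interval]\label{lem:interval}
Let $P\le Q$ be listed and let $\lambda\in\{\frac14,\frac12,\frac34\}$. With probability $1-\zeta$, in $(K/\eta\zeta)^{O(1)}$ operations one can find a listed subspace minimizing $\varphi_\lambda$ over $P\le W\le Q$ up to an additive error $\eta$.
\end{lemma}

\begin{proof}
Since $\dim Q/P=O(k)$, sampling and enumeration give a basis of $Q/P$ and the coordinates of any element of $Q$. Let $\widehat X$ be uniform on a multiset of $(K/\eta\zeta)^{O(1)}$ samples. The variable $\pi_PX$ takes $K^{O(1)}$ values. So, with probability $1-\zeta/2$, the laws of $\pi_P\widehat X$ and $\pi_PX$ are close enough that $|\HH(\pi_W\widehat X)-\psi(W)|\le\eta/4$ for all $W\ge P$.

Put $S=\pi_Q\widehat X$, and choose a representative of each coset that occurs. Let $Y\in Q/P$ be the difference between $\widehat X$ and its representative. Then $\HH(\pi_W\widehat X)=\HH(S)+\HH(\pi_{W/P}Y\mid S)$. Apply Theorem~\ref{thm:table} with error $\eta/2$.
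\end{proof}

\subsection{Trapping the optimum}
Inequalities~\eqref{eq:up} and~\eqref{eq:down} let rounding recover a fixed proportion of whatever part of $H$ is missing, or remove a fixed proportion of the excess. Since the errors in Proposition~\ref{prop:round} are multiplicative, this works even when only one dimension is wrong.

\begin{lemma}[One-sided progress]\label{lem:capture}
Let $W$ be listed. Each of the following takes $K^{O(1)}$ operations.
\begin{enumerate}
\item If $W\ge V_0$, one can find a listed $W'\ge W$ such that $b_H(W')\le0.55\,b_H(W)$ with probability at least $1/20$.
\item If $W\le V_0$, one can find a listed $W'\le W$ such that $a_H(W')\le0.55\,a_H(W)$ with probability at least $1/20$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use Proposition~\ref{prop:round} with $\gamma=1/1000$. We may assume that the quantity to be reduced is positive. Let $C$ be a large constant.

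(1) The function $x\mapsto\Pr[x+U_W\in A]$ is a source for $Y=X+U_W$, of cost $K^{O(1)}$ and slack $b_W(X)=O(k)$. We have $a_W(Y)=O(k)$ and $b_W(Y)=0$. By~\eqref{eq:up},
\[
b_H(Y)=b_H(W)+\psi(W+H)-\psi(W)\le\tfrac12b_H(W).
\]
Round $Y$ to $R$. By Markov's inequality, with probability at least $1-\gamma-\frac{1.01}{1.1}-0.01>0.07$ we obtain a valid oracle with $b_H(R)\le0.55\,b_H(W)$ and $\dim(R+W)/W\le Ck$. Form $W'$ by adjoining $\lceil Ck\rceil+10$ samples from $R$ to $W$. On this event, $W'=R+W$ with probability at least $0.99$. In every case $W'$ is listed.

(2) Draw $x$ from $A$, and let $Y$ be uniform on $A\cap(x+W)$. The indicator of this set is a source of slack $0$, sampled by rejection. Averaged over $x$, the logarithm of the expected number of trials is $\psi(W)=O(k)$. Also $a_W(Y)=0$ and $\E\,b_W(Y)=b_W(X)=O(k)$. So with probability $0.99$ the source has cost $K^{O(1)}$ and $\Delta(Y)=O(k)$. By~\eqref{eq:down},
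\[
\E\,a_H(Y)=\psi(W\cap H)-\psi(W)\le\tfrac12a_H(W).
\]
Round $Y$ to $R$. As before, with probability at least $0.06$ we obtain a valid oracle with $a_H(R)\le0.55\,a_H(W)$ and $\dim W/(R\cap W)\le Ck$.

Draw $K^{O(1)}$ samples from $W$, keep those in $R$, and let $E$ be the span of their labels. Put $W'=\chi^{-1}(E)$ if $E$ has codimension at most $Ck$ in $\chi(W)$, and $W'=W$ otherwise. On the above event, with probability at least $0.99$ we have $W'=(R\cap W)+\ker\chi$. Since $\ker\chi\le H$, this gives $a_H(W')\le a_H(R)$.
\end{proof}

Iterating this lemma alone would move too far from $V_0$. We prevent that by minimizing after every few steps, with the weight $\lambda$ moved away from $1/2$.

\begin{proposition}[Trapping]\label{prop:trap}
With probability $0.98$, in $K^{O(1)}$ operations one can find listed subspaces $P$ and $Q$ with $P\le H\le Q$.
\end{proposition}

\begin{proof}
Let $J=\lceil Ck\rceil$ with $C$ large. We call Lemma~\ref{lem:interval} with error $1/J$ and failure probability $1/(1000J)$, and assume that all these calls succeed.

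\emph{Finding $Q$.} Start with $W=V_0$ and repeat the following $J$ times. Apply Lemma~\ref{lem:capture}(1) three times in succession to obtain $W'\ge W$. Then replace $W$ by an approximate minimizer of $\varphi_{1/4}$ between $W$ and $W'$.

Each iteration increases $\varphi_{1/4}(W)$ by at most $1/J$. On the other hand,
\begin{equation}\label{eq:coercive}
\varphi_{1/4}(W)\ge\varphi_{1/4}(V_0)-a_{V_0}(X)+\tfrac14\dim W/V_0.
\end{equation}
Hence $\dim W/V_0\le4a_{V_0}(X)+4$ throughout, and $W$ stays listed with a constant independent of $C$.

Suppose that $h=b_H(W)\ge1$. With probability at least $20^{-3}$, we have $e:=b_H(W')\le0.55^3h\le h/5$. The subspace $Z=(W+H)\cap W'$ lies between $W$ and $W'$ and has codimension $e$ in $W+H$. By~\eqref{eq:up},
\[
\varphi_{1/4}(Z)-\varphi_{1/4}(W)\le-\frac h2+e+\frac{h-e}4\le-\frac1{10}.
\]
Such an iteration lowers $\varphi_{1/4}(W)$ by at least $1/20$. By~\eqref{eq:coercive}, there can be at most $20(a_{V_0}(X)+1)$ of them. For large $C$, it follows that $H\le W$ at some stage with probability at least $0.995$. This persists because $W$ only grows. Let $Q$ be the final $W$.

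\emph{Finding $P$.} Start again with $W=V_0$, now using Lemma~\ref{lem:capture}(2) and $\varphi_{3/4}$. Since $\psi(W)\ge\HH(X)-\dim W$,
\[
\varphi_{3/4}(W)\ge\varphi_{3/4}(V_0)-b_{V_0}(X)+\tfrac14\dim V_0/W.
\]
This replaces~\eqref{eq:coercive}. Suppose that $h=a_H(W)\ge1$ and $e=a_H(W')\le h/5$. Then $Z=W'+(W\cap H)$ has codimension $h-e$ in $W$, and~\eqref{eq:down} gives
\[
\varphi_{3/4}(Z)-\varphi_{3/4}(W)\le\frac h2-\frac{3(h-e)}4\le-\frac1{10}.
\]
The same count shows that the final subspace $P$ lies in $H$ with probability at least $0.995$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Construct $V_0$, $\chi$, $P$ and $Q$ as above. Apply Lemma~\ref{lem:interval} to $P\le Q$ with $\lambda=1/2$ and error $\eta/2$. Since $H$ lies in this interval, the result $V$ satisfies $d[X;U_V]\le\Delta(X)+\eta/2$. As $V$ is listed, it has an oracle of cost $K^{O(1)}$. Estimate $d[X;U_V]$ to within $\eta/2$ by Lemma~\ref{lem:nearby}. The failure probabilities, including those from treating oracles as exact, sum to less than $0.1$.
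\end{proof}

\section{Proof of the algorithmic PFR theorems}\label{sec:proofs}

Two tasks remain. We must turn an oracle into generators while using few samples. We must also reach the covering exponent $9$, since the bound $\Delta(X)\le5k$ alone would give $11$.

\subsection{From an oracle to generators}

\begin{lemma}[Extraction]\label{lem:extract}
Suppose we are given $|A|$ and an oracle of cost $K^{O(1)}$ for a nearby subspace $V$. With probability $0.9$, one can find a spanning set of $V$, and a basis of a subspace $V'\le V$ with
\[
2^{-8}\min\{|A|,|V|\}\le|V'|\le|A|.
\]
This takes $\log|A|+K^{O(1)}$ samples and $K^{O(1)}\tO(\log|A|)$ operations.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:nearby}, $A$ meets at most $L=K^{O(1)}$ cosets of $V$. Draw $s=\max\{\lfloor\log|A|\rfloor,\lceil K^C\rceil\}$ samples $x_1,\dots,x_s$, with $C$ large, and split them into two halves.

For $i,j$ in the same half, test whether $x_i+x_j\in V$ by a majority vote over $O(\log s)$ calls to the oracle. These calls need $K^{O(1)}\log s\le s/3$ samples, which we take from the other half. The same samples may serve for all pairs: each test errs with probability at most $1/(100s^2)$, so all are correct with probability $0.99$.

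Process each half in order, comparing each sample with the at most $L$ representatives found so far. A sample $x_i$ either becomes a new representative or gives a vector $x_i+x_j\in V$, where $x_j$ is an earlier representative. This takes $K^{O(1)}s\log s$ operations.

Put $r=\max\{0,\lfloor\log|A|\rfloor-8\}$. The samples $x_1,\dots,x_r$ are linearly independent with probability at least $1-2^{-8}$, since the $i$th lies in the span of the earlier ones with probability at most $2^{i-1}/|A|$. In that case the vectors obtained from indices $i\le r$ are independent, and there are at least $r-2L$ of them. As $\dim V\le\log|A|+O(k)$, their span has codimension $K^{O(1)}$ in $V$. Adding $K^{O(1)}$ uniform samples from $V$ gives a spanning set with probability $0.99$.

For the basis, find $\dim V$ by Lemma~\ref{lem:nearby}. Add uniform samples from $V$ to the independent vectors until there are at least $\min\{\dim V-8,\lfloor\log|A|\rfloor\}$ of them. Only $K^{O(1)}$ are added, and independence is preserved with probability at least $1-2^{-8}$.
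\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nearest}]
Apply Lemma~\ref{lem:extract} to the oracle constructed in the proof of Theorem~\ref{thm:local}.
\end{proof}

\subsection{The covering exponent}
We use Liao's functional
\[
\tau(Y)=\inf_{Y'}D_{\rm KL}(Y\,\|\,X+Y')+\tfrac12\big(\HH(Y)-\log|A|\big).
\]
It is nonnegative, because the infimum is at least $\max\{0,\log|A|-\HH(Y)\}$. By~\cite[Section~4]{Liao}, it is translation invariant, $\tau(X)=0$, and
\begin{equation}\label{eq:tauW}
4^{\tau(U_W)}=|A||W|/B(W)^2.
\end{equation}
Moreover, for $Y'$ independent of $Y$ and for any $S$,
\begin{equation}\label{eq:tau}
\tau(Y+Y')\le\tau(Y)+\tfrac12\big(\HH(Y+Y')-\HH(Y)\big),\qquad
\E_s\,\tau(Y\mid S=s)\le\tau(Y)+\tfrac12\II(Y:S).
\end{equation}
These two inequalities also hold for $d[X;\,\cdot\,]$ in place of $\tau$ \cite[Section~3]{Liao}. Adding $U_R$ to $Y$ and then conditioning on $\pi_RY$ gives
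\begin{equation}\label{eq:tauR}
\tau(U_R)\le\tau(Y)+d[Y;U_R].
\end{equation}

The next proof is a symmetric version of the decrement argument of~\cite{GGMT,Liao}. As in~\cite{ADGG}, the algorithm guesses which move to make. We need only a bounded number of moves, because Proposition~\ref{prop:round} does the rest.

\begin{proposition}\label{prop:nine}
In $K^{O(1)}$ operations one can produce $O(1)$ oracles of cost $K^{O(1)}$ such that, with probability $0.98$, all of them are oracles for nearby subspaces, and one of these subspaces $R$ satisfies $\tau(U_R)\le4k$.
\end{proposition}

\begin{proof}
An \emph{ensemble} $\cE$ is a procedure that generates a random source, called a \emph{member}. For independent members with laws $Y,Y'$, put
\[
\tau(\cE)=\E\,\tau(Y),\qquad \delta(\cE)=\E\,d[Y;Y'],\qquad \Psi(\cE)=\tau(\cE)+3.98\,\delta(\cE).
\]
Let $\cE^+$ generate the sum of two independent members, and let $\cE^-$ generate a random fibre of that sum, as in Lemma~\ref{lem:ops}. A \emph{move} replaces $\cE$ by $\cE^+$, by $\cE^-$, or by the constant ensemble consisting of one random member of $(\cE^-)^+$.

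\emph{Some move lowers $\Psi$ by $\delta(\cE)/1000$ in expectation.} Write $\delta=\delta(\cE)$ and $\delta^\pm=\delta(\cE^\pm)$. By~\eqref{eq:tau}, $\tau(\cE^\pm)\le\tau(\cE)+\delta/2$. So one of the first two moves works if $\min\{\delta^+,\delta^-\}\le0.874\,\delta$. Suppose otherwise.

Draw $Y_1,\dots,Y_4$ from four independent members, and condition all entropies on these members. Put
\[
T_1=Y_1+Y_2,\qquad T_2=Y_1+Y_3,\qquad T_3=Y_2+Y_3,\qquad S=Y_1+Y_2+Y_3+Y_4.
\]
A member of $(\cE^-)^+$ has the law of $T_1$ given $(T_2,S)$. With $h=\HH(Y_1)$, the chain rule gives $\HH(T_1\mid S)=h+\delta-\delta^+$ and $\HH(T_1\mid T_2,S)=h-\delta+\delta^-$. Therefore
\[
I:=\II(T_1:T_2\mid S)=2\delta-\delta^+-\delta^-,
\]
so $I\le0.252\,\delta$ and $\delta^-\le1.126\,\delta-I$.

The entropic Balog--Szemer\'edi--Gowers lemma~\cite[Lemma~A.2]{GGMT} states that, for any jointly distributed $T,T'$,
\[
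\E_z\,d\big[(T\mid T+T'=z);(T'\mid T+T'=z)\big]\le3\,\II(T:T')+2\HH(T+T')-\HH(T)-\HH(T').
\]
Apply it to $T_1,T_3$, conditioned on $S$. By symmetry the right side averages to $3I$. Given their sum $T_2$, the variables $T_1$ and $T_3$ are translates of each other. So a member of $(\cE^-)^+$ has expected self-distance at most $3I$. After the third move, the expected value of $\Psi$ is thus at most
\[
\tau(\cE)+\tfrac12\delta+\tfrac12\delta^-+11.94\,I\le\tau(\cE)+1.063\,\delta+11.44\,I\le\tau(\cE)+3.95\,\delta.
\]
This proves the claim.

\emph{One trial.} Start from the constant ensemble $\one_A$, for which $\Psi\le3.98k$. While $\delta(\cE)>k/3000$, the claim and Markov's inequality show that a random move lowers $\Psi$ by $k/(6\cdot10^6)$ with probability bounded below by an absolute constant. As $\Psi\ge0$, this can happen fewer than $10^8$ times.

Make a uniformly random number of random moves, at most $10^8$, and then draw a member $Y$. With probability bounded below, the final ensemble has $\delta(\cE)\le k/3000$ and $\tau(\cE)\le3.98k$. The triangle inequality gives $\E\,d[Y;Y]\le2\delta(\cE)$, so such an ensemble has $\E\big[\tau(Y)+15d[Y;Y]\big]\le3.99k$. Hence
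\begin{equation}\label{eq:goodY}
\tau(Y)+15\,d[Y;Y]\le4k
\end{equation}
with probability at least an absolute constant $p>0$.

A trial constructs a bounded number of sources, whichever moves are made. By Lemma~\ref{lem:ops}, the triangle inequality and~\eqref{eq:tau} for $d[X;\,\cdot\,]$, the distance to $X$, the slack and the logarithm of the cost of each source have expectation $O(k)$. For any constant $\gamma>0$, all these quantities are therefore $O_\gamma(k)$ with probability $1-\gamma$.

Now round $Y$ to $R$ by Proposition~\ref{prop:round}. With probability $1-O(\gamma)$, the trial stays within a budget of $K^{O_\gamma(1)}$ operations and gives an oracle for a subspace at distance $O_\gamma(k)$ from $X$. Let $Z$ be nearest to $Y$. Given a source satisfying the above bounds, Markov's inequality shows that $d[U_R;U_Z]\le2\Delta(Y)$ with probability at least $1/3$. In that case $d[Y;U_R]\le3\Delta(Y)\le15\,d[Y;Y]$. If also~\eqref{eq:goodY} holds, then~\eqref{eq:tauR} gives $\tau(U_R)\le4k$.

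Run $\lceil100/p\rceil$ independent trials, with $\gamma$ a sufficiently small multiple of $p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
Take the subspaces from Proposition~\ref{prop:nine} together with the one from Theorem~\ref{thm:local} for $\eta=1/2$. By~\eqref{eq:tauR}, the last has $\tau\le\Delta(X)+1/2$. Estimate $\tau$ for each candidate using~\eqref{eq:tauW} and Lemma~\ref{lem:nearby}, and select the smallest. We obtain a nearby subspace $R$ with
\[
\tau(U_R)\le\min\{4k,\Delta(X)\}+1.
\]
Let $V\le R$ be the subspace whose basis is given by Lemma~\ref{lem:extract}, so $|V|\le|A|$. Since $B(R)\le\min\{|A|,|R|\}$, Lemma~\ref{lem:nearby} shows that the number of cosets of $V$ meeting $A$ is at most
\[
\frac{K|A|}{B(R)}\cdot\frac{|R|}{|V|}\le2^8K\,\frac{|A||R|}{B(R)^2}=2^8K\cdot4^{\tau(U_R)}\le2^{10}\min\{K^9,\ K\cdot4^{\Delta(X)}\}.
\]
The failure probabilities sum to less than $1/3$. Every step before extraction uses $K^{O(1)}$ operations, so Lemma~\ref{lem:extract} gives the stated resource bounds.
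\end{proof}

\section{Lower bounds}\label{sec:lower}

Let $\operatorname{opt}(A)$ be the least number of translates of a single subspace of size at most $|A|$ that cover $A$. By~\eqref{eq:ab} we have $\Delta(U_A)\le\log\operatorname{opt}(A)$, so Theorem~\ref{thm:cover} gives $O(K\cdot\operatorname{opt}(A)^2)$ translates. We finish by showing that the sample bound has the right form, and that no guarantee of the shape $K^{o(1)}\operatorname{opt}(A)$ is possible. The algorithms below may use unlimited time, and must output a subspace $V$ with $|V|\le|A|$.

\begin{proposition}[Lower bounds]\label{prop:lower}
Let $K$ be a sufficiently large power of $4$, let $d\ge K$, and let $n=3d$. For each of the following statements there is a random set $A\subseteq\F_2^n$, with $|A+A|\le K|A|$, for which it holds with probability at least $0.9$.
\begin{enumerate}
\item An algorithm using $\log|A|+K/5$ samples and $2^d$ queries outputs a subspace needing at least $2^{K/4}$ translates to cover $A$.
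\item We have $\operatorname{opt}(A)\le2\sqrt K$, but an algorithm using $2^{d/2}$ samples and queries outputs a subspace needing at least $K$ translates.
\end{enumerate}
\end{proposition}

\begin{proof}
All error terms below tend to zero as $K\to\infty$.

(1) Let $H$ be a random $d$-dimensional subspace, let $c_1,\dots,c_K$ be independent uniform vectors, and put $A=\bigcup_i(c_i+H)$. The cosets are distinct with probability $1-o(1)$. In that case $|A|=K2^d$ and $|A+A|\le K|A|$.

Give the algorithm $\lfloor d+K/4\rfloor\ge\log|A|+K/5$ samples, each with the index of its coset. By Chebyshev's inequality, at least $K/2$ indices occur with probability $1-o(1)$. The differences between samples with equal indices then span a subspace $S$ of dimension at most $d-K/4$. Given the samples, $H$ is uniform among the $d$-dimensional subspaces containing $S$, and the unseen $c_i$ are uniform.

Answer a query positively exactly when it lies in $x+S$ for some sample $x$. The queries and the output $V$ then depend only on the samples. Each answer is wrong with probability at most $K2^{-2d}$, and $V\cap H\not\le S$ with probability at most $|V|2^{-2d}$. So with probability $1-o(1)$ this simulation is faithful and $V\cap H\le S$. Covering one coset of $H$ then takes at least $|H|/|S|\ge2^{K/4}$ translates.

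(2) Write $K=4^r$. Fix a $d$-dimensional subspace $H$, let $W$ be a random $2r$-dimensional subspace, and put $A=H\cup W$. Then $|A+A|\le K|A|$, and $H\cap W=\{0\}$ with probability $1-o(1)$. Take a subspace of codimension $r$ in $H$ and one of dimension $r$ in $W$. Their sum has size $2^d$ and covers $A$ with $2\cdot2^r$ translates.

With probability $1-o(1)$, no sample or query meets $W\setminus\{0\}$, and the algorithm behaves as it does on the input $H$. The output $V$ of that run is independent of $W$, so $V\cap W=\{0\}$ with probability $1-o(1)$. Covering $W$ then takes $K$ translates.
\end{proof}

\end{document}
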